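\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xcolor,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\dfn}[1]{\textcolor{blue}{\emph{#1}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathcal K}
\newcommand{\GG}{\mathcal G}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{The Entropy and Phase Transitions of Stone Tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using a nonrigorous Bethe ansatz, Verberkmoes and Nienhuis predicted in 1999 that tilings of the hexagonal grid by \emph{stones} (equivalently, close-packed triangular trimers) have entropy $\log(3\sqrt3/4)$ per tile. With the help of numerical evidence, they also predicted that the model freezes abruptly when the weights of the two kinds of stones reach the ratio $27/16$. We prove both predictions. We also prove, for a family of tori, the prediction of Batchelor, Suzuki, and Yung that Hamiltonian cycles of the honeycomb lattice have growth constant $3^{3/4}/2$. The main tool is a maximum principle that bounds all solutions of the Bethe equations at once.
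\end{abstract}

\maketitle

\section{Introduction}

Tilings by $2$-cell tiles are perfect matchings, and their growth rates have been computable since the work of Kasteleyn \cite{Kas}. Far less is known for $3$-cell tiles. Conway and Lagarias \cite{CL} studied two such tiles in the hexagonal grid: the \dfn{stone}, made of three mutually adjacent cells, and the \dfn{bone}, made of three cells in a line. Propp \cite{Propp} posed many problems about tiling regions called benzels with them. Defant, Li, Propp, and Young \cite{DLPY} and Defant, Foster, Li, Propp, and Young \cite{DFLPY} solved several by \emph{compression}, which turns the tilings into perfect matchings, and Byun, Ciucu, and Lee \cite{BCL} solved the four problems left open in \cite{DFLPY}. The entropy of straight trimers on the kagome lattice has also been found by a reduction to dimers \cite{DORS}.

No such reduction is known for stone tilings of the whole plane. For this model, Verberkmoes and Nienhuis \cite{VN1,VN2} obtained the entropy per tile
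\[S=\log\kappa=0.26162\ldots,\qquad\text{where}\quad\kappa=\frac{3\sqrt3}{4}.\]
As the introduction of \cite{DFLPY} points out, their calculation rests on an unproved Bethe ansatz. The eigenvectors were checked for at most five particles, and the distribution of the roots giving the largest eigenvalue was not established. We know of no earlier proof of this value.

A \dfn{covering} of a set $\Omega$ of cells is a set of disjoint stones, each meeting $\Omega$, whose union contains $\Omega$.

\begin{theorem}\label{thm:entropy}
Let $\Omega_1,\Omega_2,\ldots$ be finite sets of cells such that $\Omega_n$ has perimeter $o(|\Omega_n|)$. Then $\Omega_n$ has $\kappa^{(1+o(1))|\Omega_n|/3}$ coverings.
\end{theorem}

Let $\ii=\sqrt{-1}$ and $\omega=e^{2\pi\ii/3}$. Color the cells properly with three colors, and place the grid so that the centers of one color class form $\Z[\omega]$. The other centers are the vertices of a honeycomb graph $\HH$ whose faces are centered at the points of $\Z[\omega]$. A stone is then a face of $\HH$ paired with one of its six edges. It has \dfn{class} $c\in\Z/6\Z$ if the midpoint of the edge lies in direction $e^{\pi\ii c/3}$ from the center of the face. Stones of even class are \dfn{left stones}, and stones of odd class are \dfn{right stones}. A tiling of a torus $\C/L$, where $L\subseteq\Z[\omega]$, means an $L$-periodic tiling of the plane.

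Verberkmoes and Nienhuis also gave the two kinds of stones different weights and predicted two first-order phase transitions. Their solution covers only a two-dimensional subset of the four-dimensional space of class densities, and they relied on numerical evidence that the relevant maximizers lie in this subset \cite{VN1}. The next theorem confirms their phase diagram.

\begin{theorem}\label{thm:phase}
Consider the tilings of the torus $\C/(n\Z+n\sqrt{-3}\,\Z)$, each of which has $2n^2$ stones. Give each left stone weight $w>0$ and each right stone weight $1$. The total weight of all tilings is
\[Z_n(w)=\max\{1,\ \kappa\sqrt w,\ w\}^{2n^2}e^{O(n)}.\]
Choose a tiling with probability proportional to its weight, and let $n\to\infty$. If $16/27<w<27/16$, then the density of each of the six classes tends to $1/6$ in probability. If $w<16/27$ or $w>27/16$, then the density of the most common class tends to $1$ in probability.
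\end{theorem}

The constant $\kappa$ had appeared earlier in the study of compact polymers. Building on work of Baxter \cite{Baxter} and Suzuki \cite{Suzuki}, Batchelor, Suzuki, and Yung \cite{BSY} used a Bethe ansatz to obtain $\sqrt\kappa=3^{3/4}/2$ as the growth constant of Hamiltonian walks on $\HH$.

\begin{theorem}\label{thm:hamilton}
Let $N\geq5$ and $M\geq2$. The quotient of $\HH$ by the translations $N$ and $1+M\sqrt{-3}$, which has $V=4NM$ vertices, has $(3^{3/4}/2)^{V}e^{O(N+M)}$ Hamiltonian cycles.
\end{theorem}

Rigorous treatments of the six-vertex model \cite{BO,DKKMT,Gangloff} identify the Bethe roots of the largest eigenvalue and prove that they condense on a curve. Our proof needs neither step. Every solution of the Bethe equations gives two polynomials satisfying a pair of quadratic identities, and Poisson's inequality turns these identities into a bound on the eigenvalue, wherever the roots may lie. A single solution then shows that the bound is sharp up to a constant factor. The Bethe equations themselves are not new: they are a twisted form of the loop-weight-zero case of those in \cite{BSY}, and connections between trimers and other solvable models are discussed in \cite{VN2}. The quadratic identities are of the kind familiar from fusion at roots of unity; see, for instance, \cite{MPR}.

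Section~\ref{sec:prelim} collects two preliminary lemmas. In Section~\ref{sec:compress}, we obtain a transfer matrix from a variant of compression, and in Section~\ref{sec:diag}, we diagonalize it. Sections~\ref{sec:upper} and~\ref{sec:lower} bound its spectral radius from above and below. We prove the three theorems in Section~\ref{sec:reflect} and list open problems in Section~\ref{sec:open}. The constants $c,C>0$ and all implied constants are absolute.

\section{Preliminaries}\label{sec:prelim}

The edges of $\HH$ contained in the stones of a tiling form a perfect matching, the \dfn{shadow} of the tiling. For any perfect matching, the unmatched edges form disjoint curves, which cut the plane into \dfn{regions}. A closed curve of this kind in the plane is a \dfn{loop}. The following lemma is in the spirit of Temperley's bijection (see \cite{KPW}).

\begin{lemma}\label{lem:shadow}
The shadow of a tiling has no loop. Conversely, a doubly periodic perfect matching whose regions are all unbounded is the shadow of a tiling with the same periods.
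\end{lemma}

\begin{proof}
An innermost loop surrounds no vertex, so the edges inside it are chords. It therefore surrounds one more face than edge, and these faces cannot all be paired.

For the converse, work on the torus, and join two faces whenever they share a matched edge. This graph has as many edges as vertices. Each component contains a cycle, since its lifts are infinite. Hence each component contains exactly one cycle, and its edges can be paired bijectively with incident vertices.
\end{proof}

For $\xi\in\C$ and a function $\varphi$, write $\xi^*=-1/\xi$ and $\varphi^*(\xi)=\varphi(\xi^*)$. Let $\gd t=\arctan(\sinh t)$, and put
\[y(t)=\ii\coth(t/2),\qquad z(t)=y(t+\pi\ii/2)=e^{\ii\gd t},\qquad K(t)=\frac1{\pi\cosh t}.\]
Note that $y(t+\pi\ii)=y(t)^*$ and $\int_\R K=1$. The maps $y(t)$, $y(t)^*$, $z(t)$, and $z(t)^*$ send the strip $|\operatorname{Im}t|<\pi/2$ conformally onto the exterior of the unit disk (including $\infty$), the unit disk, the right half-plane, and the left half-plane, respectively. For a rational function $\varphi$ and real $t$, Poisson's inequality in the strip gives
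\begin{equation}\label{eq:poisson}
\begin{aligned}
\log|\varphi(y(t))|,\ \log|\varphi(y(t)^*)|&\ \leq\ \tfrac12\big(K*\log|\varphi\varphi^*\circ z|\big)(t),\\
\log|\varphi(z(t))|,\ \log|\varphi(z(t)^*)|&\ \leq\ \tfrac12\big(K*\log|\varphi\varphi^*\circ y|\big)(t).
\end{aligned}
\end{equation}
Each of these four inequalities holds when $\varphi$ has no pole in the corresponding open domain, and it is an equality when $\varphi$ also has no zero there.

For pairs $u=(u_1,u_2)$ of functions on $\R$, let $\langle u,v\rangle=\int(u_1v_1+u_2v_2)$ and
\[\KK u=\tfrac12(K*u_2,\ K*u_1),\qquad \sigma=(K,0),\qquad\Gamma=(0,\log|y|).\]
The operator $\KK$ is symmetric, preserves positivity, and has norm $1/2$ on $L^1$ and on $L^\infty$. With $x=2\cosh(2t/3)$, define
\[\Phi=\frac12\Big(\log\frac{x+2}{x-1},\ \log\frac{x+1}{x-2}\Big),\qquad \nu=\frac2{\pi\sqrt3}\Big(\frac1{x-1},\ \frac1{x+1}\Big),\qquad\Theta_a(t)=\int_{|t'|>|t|}\nu_a(t')\,dt'.\]

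\begin{lemma}\label{lem:explicit}
We have $\Phi=\KK\Phi+\Gamma$, $\nu=\KK\nu+\sigma$, and $\langle\sigma,\Phi\rangle=\langle\nu,\Gamma\rangle=2S$. Moreover, $3S\Theta_2\leq\Phi_2$ everywhere, and $3S\Theta_1\leq\Phi_1$ wherever $\Phi_1\leq2S$.
\end{lemma}

\begin{proof}
Put $x_+=x(t+\pi\ii/2)$. Then $\operatorname{Re}x_+=x/2$ and $|x_+|^2=x^2-3$, so
\[|x_+\pm2|=x\pm1,\qquad|x_+\pm1|^2=(x\pm2)(x\mp1).\]
The four functions
\[2\Phi_1,\qquad2\Phi_2-2\log|y|=\log\Big(\frac{x+1}{x-2}\tanh^2\frac t2\Big),\qquad2\nu_2,\qquad2\nu_1-2K\]
extend holomorphically to the strip and are bounded apart from logarithmic singularities on its boundary. (The poles of $\nu_1$ and $K$ at $\pm\pi\ii/2$ cancel.) Their real parts on the boundary are $\Phi_2$, $\Phi_1$, $\nu_1$, and $\nu_2$, respectively. Poisson's formula now gives the two equations. Evaluating the second function at $0$ gives $\langle\sigma,\Phi\rangle=\log(27/16)=2S$, and $\langle\nu,\Gamma\rangle=\langle\nu,\Phi-\KK\Phi\rangle=\langle\sigma,\Phi\rangle$.

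Let $m(v)=\frac4\pi\arcsin(e^v/2)-\frac23$. Differentiation shows that $\Theta_1=m(\Phi_1)$ and $\Theta_2=-m(-\Phi_2)$. Since $m$ is convex and $m(0)=0$, the ratio $m(v)/v$ is increasing. Since $27/32<\sqrt3/2$, we have $m(2S)<2/3$. Thus $m(v)/v\leq1/(3S)$ for all $v\leq2S$.
\end{proof}

\section{Compression}\label{sec:compress}

Fix $N\geq1$, and consider tilings invariant under translation by $N$. The horizontal line through $m\omega$ is \dfn{level} $m$. The vertical edge with midpoint $\frac12+p+m\omega$ has \dfn{position} $p$, and it is \dfn{vacant} if it is not in the shadow. The zigzag of slanted edges between consecutive levels is a \dfn{row}. A matched slanted edge joins a vacant edge at position $p$ to a vacant edge on the next level, at position $p$ (a \dfn{left step}) or $p+1$ (a \dfn{right step}). The vacant edges thus lie on nonintersecting paths, say $k$ per period.

Suppose $k\geq1$, and number the paths from left to right. On each level, \dfn{gap} $i$ consists of the faces between paths $i$ and $i+1$. A gap has one more face than it has matched vertical edges. So exactly one of its faces, the \dfn{spare face}, is paired with a step, and this face determines the other pairings in the gap. We may therefore compress each gap to a single vertex, which must be matched to a step:
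\begin{itemize}
\item a right step of path $i$ is matched to gap $i$ below it (class $2$) or gap $i-1$ above it (class $5$);
\item a left step of path $i$ is matched to gap $i-1$ below it (class $1$) or gap $i$ above it (class $4$).
\end{itemize}
The other stones in a gap have class $0$ if the spare face is in a stone of class $1$ or $5$, and they have class $3$ otherwise.

A gap is \dfn{open} if it is matched to a step above it. The number $l$ of open gaps per period is the same on every level. A \dfn{state} records the vacant edges and open gaps of a level, so there are $3^N$ states. A \dfn{transition} between states is a choice of the steps in one row and of the gaps matched to them. We assign all stones of those gaps to the transition. When $l=0$, each state has two outgoing transitions: all steps go left, or all go right. When $k=0$, there is one state with two transitions, one for each way of pairing the faces of a level.

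Let $\tau\in\R^3$ satisfy $\tau_1+\tau_2+\tau_3=0$. Give weights $e^{\tau_1}$, $e^{\tau_2}$, and $e^{\tau_3}$ to the stones with classes in $\{0,1\}$, $\{2,5\}$, and $\{3,4\}$, respectively. Let $W$ be the resulting transfer matrix, and let $W_{k,l}$ be its block with given $k$ and $l$. The translation $\mathsf S$ of states commutes with $W$ and has finite order. The total weight of the tilings of a torus with horizontal period $N$ and with $M$ rows is $\tr(\mathsf S^dW^M)$ for some $d$, so it is at most
\begin{equation}\label{eq:trace}
3^N\rho(W)^M,
\end{equation}
where $\rho$ denotes the spectral radius.

Now let $l\geq1$. A \dfn{labeled state} $(p,j)$ consists of strictly increasing integer sequences with $p_{i+k}=p_i+N$ and $j_{r+l}=j_r+k$, listing the positions of the paths and the indices of the open gaps. If gap $j_r$ is matched to the step of path $i_r$, then the paths strictly between $i_r$ and $i_{r+1}$ are matched to all but one of the gaps $i_r,\ldots,i_{r+1}-1$ above them. Call the omitted gap $j_r'$. Thus a transition from $(p,j)$ to $(p',j')$ is a sequence with $i_{r+l}=i_r+k$ such that
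\begin{equation}\label{eq:transition}
\begin{gathered}
j_r\in\{i_r-1,i_r\},\qquad j'_{r-1}<i_r\leq j'_r,\\
p'_a-p_a=\begin{cases}1&\text{if $a=i_r=j_r$ or $i_r<a\leq j_r'$ for some $r$,}\\0&\text{otherwise.}\end{cases}
\end{gathered}
\end{equation}
The labelings of a state form a free orbit under the commuting maps
\[R(p,j)=\big((p_{i+1})_i,(j_r-1)_r\big),\qquad R'(p,j)=\big(p,(j_{r+1})_r\big).\]

\begin{lemma}\label{lem:winding}
Consider a tiling of $\C/(N\Z+M\omega\Z)$ with $l\geq1$ and with $n_c$ stones of class $c$. Suppose the labeled state on level $M$ is obtained from that on level $0$ by applying $R^AR'^B$. Then
\[NA=n_2+n_5,\qquad NB=n_0+n_1+n_2+n_5,\qquad kB-lA=n_1+n_5.\]
\end{lemma}

\begin{proof}
The left sides are the total increments of $\sum_{i=1}^kp_i$, $\sum_{r=1}^lp_{i_r}$, and $\sum_{r=1}^lj_r$. The first and third identities are immediate from \eqref{eq:transition}. From one level to the next, $p_{i_r}$ increases by $1$ if the step of path $i_r$ has class $2$. It then increases by the sizes of the gaps between the old and the new path $i_r$. As $r$ varies, these are exactly the gaps whose spare faces have class $1$ or $5$, and their other faces account for all stones of class $0$.
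\end{proof}

Let $e_2(a,b,c)=ab+bc+ca$. Multiply the third identity by $NM$, and use the first two together with $kM=n_1+n_2+n_4+n_5$, $lM=n_1+n_2$, and $NM=\sum_cn_c$. The result is an identity of Verberkmoes and Nienhuis \cite{VN2}:
\begin{equation}\label{eq:quadratic}
e_2(n_0,n_2,n_4)=e_2(n_1,n_3,n_5).
\end{equation}
It holds on every torus, since we can pass to a cover and rotate so that $l\geq1$.

For $\alpha,\beta\in\C^\times$, consider the functions $\psi$ on labeled states that satisfy
\begin{equation}\label{eq:twist}
\psi\circ R=(-1)^{k-1}\alpha^{-1}\psi,\qquad\psi\circ R'=(-1)^{l-1}\beta\psi.
\end{equation}
We identify them with arbitrary functions on the set where $0\leq p_1<\dots<p_k<N$ and $0\leq j_1<\dots<j_l<k$. Define $(T_{\alpha,\beta}\psi)(p',j')=\sum\psi(p,j)$, summing over all transitions into $(p',j')$. Suppose that
\begin{equation}\label{eq:fields}
(-1)^{k-1}\alpha=e^{N(\tau_2-\tau_1)},\qquad(-1)^{l-1}\beta=e^{N(\tau_3-\tau_1)}.
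\end{equation}
A tiling as in Lemma~\ref{lem:winding} contributes $e^{NA(\tau_2-\tau_1)-NB(\tau_3-\tau_1)}$ to $\tr T_{\alpha,\beta}^M$, and this is $e^{-NM\tau_3}$ times its weight. Since this holds for every $M$,
\begin{equation}\label{eq:radius}
\rho(W_{k,l})=e^{N\tau_3}\rho(T_{\alpha,\beta}).
\end{equation}

\section{Diagonalization}\label{sec:diag}

Fix $1\leq l\leq k\leq N$, and let $s(y,z)=(1+yz)/(y-z)$. A \dfn{Bethe solution} is a list of $k+l$ distinct nonzero complex numbers $z_1,\ldots,z_k,y_1,\ldots,y_l$ such that
\begin{equation}\label{eq:bethe}
z_i^N\prod_{r=1}^ls(y_r,z_i)=\alpha\quad(1\leq i\leq k),\qquad\prod_{i=1}^ks(y_r,z_i)=\beta\quad(1\leq r\leq l).
\end{equation}
Extend $(z_i)$ periodically. Define $\phi_j(y)$ for $j\in\Z$ by $\phi_0=1$ and $\phi_j=s(y,z_j)\phi_{j-1}$, so that $\phi_{j+k}(y_r)=\beta\phi_j(y_r)$. Put
\[\psi_z(p,j)=\prod_{i=1}^kz_i^{-p_i}\cdot\det\big(\phi_{j_r}(y_{r'})\big)_{r,r'=1}^l.\]
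The \dfn{Bethe vector} $\psi$ is the sum of $\sgn(\pi)\psi_{\pi z}$ over all permutations $\pi$ of $z_1,\ldots,z_k$.

\begin{proposition}\label{prop:bethe}
The Bethe vector satisfies \eqref{eq:twist} and $T_{\alpha,\beta}\psi=\Lambda\psi$, where
\[\Lambda=(1-\beta^{-1}z_1\cdots z_k)\,y_1\cdots y_l.\]
For a dense set of pairs $(\alpha,\beta)$, there is a basis of Bethe vectors.
\end{proposition}

\begin{proof}
The formula for $\psi$ makes sense even when $p$ and $j$ are not increasing. If $\tilde z_i=z_{i-1}$, then \eqref{eq:bethe} gives $\psi_z\circ R=\alpha^{-1}\psi_{\tilde z}$. This proves the first equation in \eqref{eq:twist}, and cycling the rows of the determinant proves the second.

Fix $(p',j')$. We claim that we may sum over all solutions of \eqref{eq:transition}, including those in which $j$ or $p$ has a repeated term. If $j_r=j_{r+1}$, then the determinant vanishes. If $p_a=p_{a+1}$, then path $a$ steps left and path $a+1$ steps right, so \eqref{eq:transition} shows that $a$ is not a term of $j$. By \eqref{eq:twist}, we may assume $1\leq a<k$. Exchanging $z_a$ and $z_{a+1}$ changes $\phi_b$ only for $b\equiv a\pmod k$, so it fixes $\psi_z(p,j)$. Hence $\psi(p,j)=0$, and the claim follows.

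We evaluate the enlarged sum for each $\psi_z$ separately, one row of the determinant at a time. Since $z_i\phi_i+\phi_{i-1}=y(\phi_i-z_i\phi_{i-1})$, row $r$ becomes
\[\sum_{j'_{r-1}<i\leq j'_r}(z_i\phi_i+\phi_{i-1})\,z_{i+1}\cdots z_{j'_r}=y\big(\phi_{j'_r}-z_{j'_{r-1}+1}\cdots z_{j'_r}\,\phi_{j'_{r-1}}\big).\]
Here $\phi_{j'_0}=\beta^{-1}\phi_{j'_l}$. These cyclic row operations have determinant $1-\beta^{-1}z_1\cdots z_k$, so the sum equals $\Lambda\psi_z(p',j')$.

For the last assertion, substitute $\alpha=\epsilon^N$ and $z_i=\epsilon\zeta_i$. At $\epsilon=0$, the equations become $y_r^{-k}=\beta$ and $\zeta_i^N=y_1\cdots y_l$. Choosing $l$ distinct roots $y_r$ and then $k$ distinct roots $\zeta_i$ gives $\binom kl\binom Nk$ solutions. Each has an invertible triangular Jacobian, so it persists for small $\epsilon$ and nearby $\beta$. As $\epsilon\to0$,
\[\epsilon^{p_1+\dots+p_k}\psi(p,j)\longrightarrow\det(\zeta_i^{-p_a})\det(y_{r'}^{-j_r}).\]
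The second factors form a basis of the functions of $j$, because they are the minors of an invertible Vandermonde matrix. For each of them, the first factors likewise form a basis of the functions of $p$. So a basis of Bethe vectors exists for a nonempty open set of pairs $(\alpha,\beta)$. The set of all such pairs is constructible by Chevalley's theorem, and it is therefore dense.
\end{proof}

To a Bethe solution we attach the numbers $a=\ii^{N+l}\alpha$ and $b=\ii^k\beta$ and the rational functions
\[X(\xi)=\ii^k\prod_{i=1}^ks(\xi,z_i),\qquad Y(\xi)=\ii^{N+l}\xi^N\prod_{r=1}^ls(y_r,\xi).\]
They satisfy $X^*=1/X$ and $Y^*=1/Y$, and \eqref{eq:bethe} says that $Y(z_i)=a$ and $X(y_r)=b$.

\begin{lemma}\label{lem:fg}
Choose $\gamma$ with $\gamma^3=ab$. Then
\[f=\gamma^{-1}(XY-aX-bY)\qquad\text{and}\qquad g=\gamma\Big(\frac YX-\frac1{aX}-\frac Yb\Big)\]
are polynomials of degree at most $N$. The coefficient $f_N$ of $\xi^N$ in $f$ has modulus $|\beta\Lambda/\gamma|$, and
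\begin{equation}\label{eq:fg}
ff^*=g+g^*+\chi_1,\qquad gg^*=f+f^*+\chi_2,
\end{equation}
where $\chi_1=\gamma^{-2}(1+a^2+b^2)$ and $\chi_2=\gamma^2(1+a^{-2}+b^{-2})$.
\end{lemma}

\begin{proof}
Up to additive and multiplicative constants, $f$ and $g$ are $(X-b)(Y-a)$ and $(1/X-1/b)(Y-1/a)$. The finite poles of $X$, $1/X$, and $Y$ are simple and lie among the points $z_i$, $z_i^*$, and $y_r$, respectively. At each of them, the other factor vanishes. At infinity, $X\to\ii^k\prod z_i$ and $|Y/\xi^N|\to\prod|y_r|$. The identities \eqref{eq:fg} follow by expanding both sides.
\end{proof}

\section{Majorization}\label{sec:upper}

Let $h_1=\max_i\tau_i$ and $h_2=-\min_i\tau_i$, so that $|\tau|^2=2(h_1^2-h_1h_2+h_2^2)$. We need two kinds of $\tau$:
\begin{enumerate}
\item[(I)] $h_1\leq S$, in which case we put $P(\tau)=S+|\tau|^2/(6S)$;
\item[(II)] $\tau$ is a permutation of $(3S/2,-S/2,-S)$, in which case we put $P(\tau)=3S/2$.
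\end{enumerate}

\begin{proposition}\label{prop:poly}
Let $\tau$ be of type \textup{(I)} or \textup{(II)}. If polynomials $f,g$ of degree at most $N$ satisfy \eqref{eq:fg} with constants $|\chi_1|\leq4e^{2Nh_1}$ and $|\chi_2|\leq4e^{2Nh_2}$, then $|f_N|\leq6e^{NP(\tau)}$.
\end{proposition}

\begin{proof}
Let $h=(h_1,h_2)$, and define
\[u_1=\frac1N\log\frac{|ff^*\circ z|}{36},\qquad u_2=\frac1N\log\frac{|gg^*\circ y|}{36}.\]
Apply \eqref{eq:poisson} to $g$ in both half-planes, to $f$ in the disk, and to $f/\xi^N$ outside the disk. This bounds every term on the right sides of \eqref{eq:fg}, and we obtain the componentwise inequality
\begin{equation}\label{eq:obstacle}
u\leq\max\{\KK u+\Gamma,\ 2h\}.
\end{equation}
The inequality for $f/\xi^N$ at $y(0)=\infty$ gives $|f_N|\leq6e^{N\langle\sigma,u\rangle/2}$. So we must show that $\langle\sigma,u\rangle\leq2P(\tau)$.

\emph{Type \textup{(I)}.} Let $\Psi=\max\{u-\Phi,0\}$. This function is bounded, because $u-\Gamma$ is bounded above and $\Phi\geq\Gamma$. By \eqref{eq:obstacle} and Lemma~\ref{lem:explicit},
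\[\Psi\leq\max\{\KK\Psi,\ 2h-\Phi\}.\]
If $\tau=0$, then $\Psi\leq\KK\Psi$, so $\Psi=0$ and $\langle\sigma,u\rangle\leq2S$. This is all that Theorems~\ref{thm:entropy} and~\ref{thm:hamilton} require.

In general, let $D\subseteq\R\times\{1,2\}$ be the set where $\Psi>\KK\Psi$. On $D$, we have $0<\Psi\leq2h-\Phi$. Iterating the inequality $\Psi\leq1_D(2h-\Phi)+1_{D^c}\KK\Psi$ gives
\[\langle\sigma,\Psi\rangle\leq\langle\eta,2h-\Phi\rangle,\qquad\text{where}\quad\eta=1_D\tilde\eta,\quad\tilde\eta=\sum_{n\geq0}(\KK1_{D^c})^n\sigma.\]
Let $\GG=\sum_{n\geq0}\KK^n$. From $\tilde\eta=\sigma+\KK(\tilde\eta-\eta)$, we get $\nu-\GG\eta=\tilde\eta-\eta\geq0$.

The operator $\GG$ is convolution with a symmetric matrix of even measures $\GG_{ab}$. These have mass $4/3$ if $a=b$ and mass $2/3$ otherwise, and their only possible atom is at $0$. Put $d_a=\int\eta_a$. Since $\nu\geq\GG\eta$,
\[\langle\eta,\Theta\rangle\geq\sum_{a,b}\iint\eta_a(t)\,\eta_b(t')\,\GG_{ab}\big((|t|-|t'|,\infty)\big)\,dt\,dt'=\frac23(d_1^2+d_1d_2+d_2^2).\]
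For the equality, exchange $(a,t)$ with $(b,t')$ and average; this replaces the measure of the half-line by half the total mass. Since $h_1\leq S$, Lemma~\ref{lem:explicit} gives $\Phi\geq3S\Theta$ on $D$. Therefore
\[\langle\sigma,\Psi\rangle\leq2\big(h_1d_1+h_2d_2-S(d_1^2+d_1d_2+d_2^2)\big)\leq\frac{2(h_1^2-h_1h_2+h_2^2)}{3S}=\frac{|\tau|^2}{3S}.\]
Adding $\langle\sigma,\Phi\rangle=2S$ finishes this case.

\emph{Type \textup{(II)}.} Here $2h=(3S,2S)$. Let $m=\max\{\sup u_1,3S\}$. By \eqref{eq:obstacle}, we have $u_2\leq m/2+v$, where $v=\max\{\log|y|,S/2\}$. Both $K$ and $v$ are even and nonincreasing in $|t|$, so $K*v$ is largest at $0$. The involution $t\mapsto\log\coth(t/2)$ of $(0,\infty)$ preserves $K(t)\,dt$. Writing $G=0.91596\ldots$ for Catalan's constant, we find
\[(K*v)(0)=\int_\R K(t)\max\{|t|,S/2\}\,dt\leq\frac{4G}\pi+\frac{S^2}{4\pi}<1.172<\frac{9S}2.\]
Now \eqref{eq:obstacle} gives $m\leq\max\{m/4+9S/4,\,3S\}$. Hence $m=3S$ and $\langle\sigma,u\rangle\leq3S$.
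\end{proof}

\begin{proposition}\label{prop:upper}
A torus with horizontal period $N$ and with $M$ rows has at most $3^N6^M\kappa^{NM}$ tilings. For each vector $q$, at most $3^N6^M\kappa^{3e_2(q)NM}$ of them satisfy
\[(n_0+n_1,\ n_2+n_5,\ n_3+n_4)=NMq.\]
\end{proposition}

\begin{proof}
We claim that $\rho(W)\leq6e^{NP(\tau)}$ for both types of $\tau$. A block with $l=0$ has spectral radius at most $2e^{Nh_1}$, and $h_1\leq P(\tau)$ because $|\tau|^2\geq3h_1^2/2$. Now let $l\geq1$. At the point \eqref{eq:fields}, the moduli of $1/\gamma$, $a/\gamma$, and $b/\gamma$ are $e^{N\tau_1}$, $e^{N\tau_2}$, and $e^{N\tau_3}$. So the bounds on $\chi_1$ and $\chi_2$ in Proposition~\ref{prop:poly} hold throughout a neighborhood of this point. By Proposition~\ref{prop:bethe} and Lemma~\ref{lem:fg}, we have $|\beta/\gamma|\,\rho(T_{\alpha,\beta})\leq6e^{NP(\tau)}$ on a dense subset of the neighborhood. Continuity and \eqref{eq:radius} prove the claim.

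Taking $\tau=0$ in \eqref{eq:trace} gives the first assertion. For the second, it suffices to find $\tau$ with $P(\tau)-\tau\cdot q\leq3Se_2(q)$. Both types are closed under permutations, so assume $q_1\geq q_2\geq q_3$. If $q_1\leq2/3$, then $\tau_i=S(3q_i-1)$ is of type (I) and gives equality. Otherwise, take $\tau=(3S/2,-S/2,-S)$. The required inequality becomes $2q_2+\frac52q_3\leq3e_2(q)$. It is an equality at $(1,0,0)$, $(\frac23,\frac13,0)$, and $(\frac23,\frac16,\frac16)$. The point $q$ lies in the triangle with these vertices, and $e_2(q)=(1-|q|^2)/2$ is concave there.
\end{proof}

\section{A Large Eigenvalue}\label{sec:lower}

\begin{proposition}\label{prop:lower}
For every $N\geq5$, there is an odd $k$ with the following property: for every $H\geq1$, there are at least $(c\kappa^N)^H$ sequences of $H$ consecutive transitions with $k$ paths.
\end{proposition}

\begin{proof}
A sequence of transitions remains valid if we keep $p_1,\ldots,p_k$ and increase $N$. So we may assume that
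\[N=3l+2,\qquad k=2l+1,\qquad l\text{ is odd}.\]
If $|\alpha|=|\beta|=1$, then the number of sequences is at least the sum of the moduli of the entries of $T_{\alpha,\beta}^H$. It therefore suffices to find an eigenvalue of modulus at least $c\kappa^N$ for one such pair $(\alpha,\beta)$.

\emph{Step 1: The roots.} We look for $z_i=z(\lambda_i)$ and $y_r=y(\mu_r)$ with $\lambda_i$ and $\mu_r$ real. Since $s(y(\mu),z(\lambda))=z(\lambda-\mu)$, the equations \eqref{eq:bethe} with $\alpha=1$ and $\beta=-\ii$ follow from
\begin{align}
N\gd\lambda_i+\sum_r\gd(\lambda_i-\mu_r)&=\pi(2i-k-1),\label{eq:log1}\\
\sum_i\gd(\mu_r-\lambda_i)&=\pi(2r-l-\tfrac12).\label{eq:log2}
\end{align}
Following Yang and Yang \cite{YY}, we view these as the equations for a critical point of
\[N\sum_iV(\lambda_i)+\sum_{i,r}V(\lambda_i-\mu_r)-\pi\sum_i(2i-k-1)\lambda_i-\pi\sum_r(2r-l-\tfrac12)\mu_r,\]
where $V'=\gd$. Replacing $V(t)$ by $\pi|t|/2$ changes this function by a bounded amount; call the result $E$. Suppose $p$ of the $\lambda_i$ and $q$ of the $\mu_r$ equal $1$ (or all of these equal $-1$), and the others are $0$. Then
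\[E\geq\tfrac\pi2\big(Np+p(l-q)+q(k-p)\big)-\pi\big(p(k-p)+q(l-q)+\tfrac q2\big)=\pi(p^2-pq+q^2).\]
For a general vector $v=(\lambda,\mu)$, it follows that
\[E(v)=\int_0^\infty\big(E(1_{v>x})+E(-1_{v<-x})\big)\,dx\geq\pi\|v\|_\infty.\]
So the original function has a minimum, which solves \eqref{eq:log1} and \eqref{eq:log2}.

The $\lambda_i$ and the $\mu_r$ are strictly increasing because $\gd$ is. Put $\theta_i=\gd\lambda_i\in(-\pi/2,\pi/2)$. Adding all the equations gives $\sum\theta_i=\pi l/(2N)\in(0,\pi/2)$. Hence $\prod z_i\neq\beta$, and \eqref{eq:log2} shows that no $\mu_r$ is $0$. We thus have a Bethe solution with $\Lambda\neq0$. Equation \eqref{eq:log1} also gives $|\theta_{l+1}|<\pi/6$, so $|\lambda_{l+1}|<1$.

\emph{Step 2: The Bethe vector is nonzero.} Let $n=l-1$. We evaluate $\psi$ at $j=(0,1,\ldots,n)$, with $p_a=a$ for $1\leq a\leq n$ and $p_a=a+(N-k)/2$ for $n<a\leq k$. We have
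\begin{equation}\label{eq:det}
\det\big(\phi_{r-1}(y_{r'})\big)=\pm\prod_{r<r'}(y_{r'}-y_r)\cdot\frac{\prod_{1\leq i\leq i'\leq n}(1+z_iz_{i'})}{\prod_{i\leq n}\prod_r(y_r-z_i)}.
\end{equation}
This is a form of a determinant lemma of Krattenthaler \cite{Kra}. To check it, consider the coefficient determinant of the polynomials $\prod_{i\leq m}(1+yz_i)\prod_{m<i\leq n}(y-z_i)$ for $0\leq m\leq n$. It has degree at most $n(n+1)$ in the $z_i$ and equals $\pm1$ at $z=0$. It vanishes when $z_iz_{i'}=-1$ with $i\leq i'$, since the polynomials then have a common root.

Group the terms of $\psi(p,j)$ by the set $I$ of indices of the first $n$ variables. Up to a common factor, the contribution of $I$ is
\[\frac{\prod_{i\leq i'\text{ in }I}(1+z_iz_{i'})}{\prod_{i\in I}(-1)^i\prod_r(y_r-z_i)}\ \det(z_i^{-p_a})_{i\in I,\,a\leq n}\ \det(z_i^{-p_a})_{i\notin I,\,a>n}.\]
We compute arguments up to constants independent of $I$. Let $\theta_I=\sum_{i\in I}\theta_i$. The numerator has argument $l\theta_I/2$. The two determinants are Vandermonde determinants in ordered points of a semicircle, and the means of their exponents differ by $N/2$, so their product has argument $N\theta_I/2$. Finally, $s(y,z)=-z\,\overline{(y-z)}/(y-z)$ when $y$ is imaginary and $|z|=1$. By continuity in $\lambda$, the argument of $y_r-z(\lambda)$ is therefore $\frac12(\gd\lambda-\gd(\lambda-\mu_r))$ up to a constant. By \eqref{eq:log1}, the denominator has argument $(N+l)\theta_I/2$. All contributions are thus nonzero with the same argument, and $\psi\neq0$.

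\emph{Step 3: The size of $\Lambda$.} The polynomial $F=(X-b)(Y-a)$ has degree $N$, and its leading coefficient has modulus $|\Lambda|$. For our roots, $X$ is a Blaschke product for the left half-plane and $Y$ is a Blaschke product for the unit disk. So $X=b$ only on the imaginary axis, and $Y=a$ only on the unit circle.

As a function of $\lambda_i$, the left side of \eqref{eq:log1} has positive derivative and range $(-\pi k,\pi k)$. Hence the zeros of $Y-a$ in the right half-plane are exactly the $z_i$, and they are simple. Likewise, the left side of \eqref{eq:log2} has range $(-\pi k/2,\pi k/2)$, so the zeros of $X-b$ outside the closed disk are exactly the $y_r$, and they are simple. All these zeros are canceled by poles. Thus $F$ has no zeros in the right half-plane or outside the closed disk.

Put $u=(\log|FF^*\circ z|,\log|FF^*\circ y|)$ and $v=(\log|F^*\circ z|,\log|F^*\circ y|)$. The equality cases of \eqref{eq:poisson} give $u=\KK u+N\Gamma+v$ and $2\log|\Lambda|=\langle\sigma,u\rangle$. These functions have at worst logarithmic singularities and linear growth, so we may pair them with $\nu$. Lemma~\ref{lem:explicit} yields
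\[2\log|\Lambda|=2NS+\langle\nu,v\rangle=2NS+(K*v_1)(0)+\langle\nu,\KK v\rangle.\]
It remains to show that $K*v_1$ and $K*v_2$ are at least $-C(1+|t|)$.

Keeping one factor of each Blaschke product gives $|X(z(t)^*)|\leq\tanh(|t-\lambda_{l+1}|/2)$ and $|Y(y(t)^*)|\leq\tanh(|t|/2)$. Hence
\[\log|X(z(t)^*)-b|\geq-1-|t|,\qquad\log|Y(y(t)^*)-a|\geq-|t|.\]
Now apply \eqref{eq:poisson} to $X-b$ in the left half-plane and to $Y-a$ in the disk. Both functions are bounded by $2$ there. So the convolutions of $K$ with $\log|X(y(t)^*)-b|$ and with $\log|Y(z(t)^*)-a|$ are at least $-2-2|t|-\log2$. Together, these four bounds give the required estimate.
\end{proof}

\section{Reflection}\label{sec:reflect}

To pass between boundary conditions, we glue configurations to mirror images. The \dfn{strip} of height $H$ consists of the vertices of $\HH$ between levels $0$ and $H$ and the faces on levels $1,\ldots,H-1$. A \dfn{band} is an $N$-periodic perfect matching of the vertices of the strip that has no loop; it may use the vertical edges on levels $0$ and $H$. By the proof of Lemma~\ref{lem:shadow}, the shadow of an $N$-periodic covering of the strip is a band.

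\begin{lemma}\label{lem:multiplicity}
A band is the shadow of at most $4^N2^{H+1}$ coverings of period $N$.
\end{lemma}

\begin{proof}
Work modulo $N$, and join faces that share a matched edge. If a covering exists, then each component of this graph has at most one cycle. Two coverings that use the same faces on levels $0$ and $H$ differ by reversing the pairings along some of the cycles. A contractible cycle would surround a loop. So every cycle has at least $N$ faces, and there are at most $H+1$ cycles.
\end{proof}

In a band, a curve of unmatched edges that starts on the boundary is a \dfn{cap} if it ends on the same level, and it is a \dfn{crossing} otherwise. The \dfn{type} of the band records whether each vertical boundary edge is matched, the left end of a cap, the right end of a cap, or the end of a crossing. It also records which ends are joined by crossings, modulo $N$. There are at most $N16^N$ types, and the type determines which ends are joined by caps.

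Given bands of one type, we can stack them, reflecting every second one in a horizontal line. Between consecutive bands we insert a \dfn{seam}, which is a single row whose steps all go right or all go left. The result is a perfect matching of $\HH$.

\begin{lemma}\label{lem:glue}
All regions of the stacked matching are unbounded. If two bands with odd $k$ alternate and all seams go right, then the unmatched edges form a Hamiltonian cycle of the quotient of $\HH$ by $N$ and $1+(H+1)\sqrt{-3}$.
\end{lemma}

\begin{proof}
Consider a seam going right; the other case is symmetric. The step of path $i$ joins gap $i$ below the seam to gap $i-1$ above it. Take a cap with ends on paths $i<i'$; such a cap is present on both sides of the seam. The step of path $i$ joins the region just inside the lower cap to the region just outside the upper cap. The step of path $i'$ joins the region just inside the upper cap to the region just outside the lower cap. By induction on the depth of nesting, every region of a band is joined to an \dfn{outer} region, meaning one enclosed by no cap.

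If there are no crossings, then the outer regions are unbounded, because bands have no loops. Otherwise, each band has one outer region $O_m$ between its crossings $m$ and $m+1$. The step at the end of crossing $m$ joins $O_m$ to the region $O'_{m-1}$ of the next band. Continuing upward shows that all regions are unbounded.

In the second situation, the two seams join $O_m$ to $O'_{m-1}$ and then to $O_{m-2}$. The indices are taken modulo the number of crossings per period, which is odd because $k$ is odd. So the torus has just one region. The unmatched edges form disjoint noncontractible cycles, and such cycles cut a torus into as many regions as there are cycles.
\end{proof}

\begin{lemma}\label{lem:bands}
Let $N\geq5$ and $H\geq1$. There are at most $\kappa^{NH}C^{N+H}$ bands. Some type with odd $k$ contains at least $\kappa^{NH}C^{-N-H}$ bands.
\end{lemma}

\begin{proof}
Suppose a type contains $Q$ bands. Stacking $2m$ of them periodically gives $Q^{2m}$ distinct shadows on a torus with $2m(H+1)$ rows, by Lemmas~\ref{lem:glue} and~\ref{lem:shadow}. Applying Proposition~\ref{prop:upper} and letting $m\to\infty$ gives $Q\leq(6\kappa^N)^{H+1}$. This proves the first claim.

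A sequence of $H$ transitions extends to a periodic covering of the strip, by pairing the remaining matched edges on levels $0$ and $H$ within their gaps. Distinct sequences give distinct coverings. The second claim now follows from Proposition~\ref{prop:lower}, Lemma~\ref{lem:multiplicity}, and the pigeonhole principle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hamilton}]
Lemmas~\ref{lem:glue} and~\ref{lem:bands}, with $H=M-1$, give at least $\kappa^{2NM}e^{-O(N+M)}$ Hamiltonian cycles. Conversely, a Hamiltonian cycle is the complement of a perfect matching. It crosses level $0$, since otherwise $k=0$ and every row is a separate cycle. Cutting along that level therefore gives a band of height $2M$, and Lemma~\ref{lem:bands} gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
Let $n\geq5$. Stacking two bands of height $n-1$, with one seam in each direction, gives $Z_n(1)\geq\kappa^{2n^2}e^{-O(n)}$. Reflection in the imaginary axis exchanges left and right stones, so $Z_n(w)\geq w^{n^2}Z_n(1)$ by the AM--GM inequality. The tilings that use a single class have weights $1$ and $w^{2n^2}$. This proves the lower bound.

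Now fix the densities $r_0,\ldots,r_5$ of the six classes; there are polynomially many choices. Let $U=r_0+r_2+r_4$. By \eqref{eq:quadratic},
\[E:=e_2(r_0,r_2,r_4)=e_2(r_1,r_3,r_5)\leq\tfrac13\min\{U,1-U\}^2.\]
Our torus has horizontal period $n$ and $2n$ rows. After a rotation by $\pm120^\circ$, it has horizontal period $2n$ and $n$ rows. So Proposition~\ref{prop:upper} applies with each of the three groupings
\[01\,|\,25\,|\,34,\qquad23\,|\,41\,|\,50,\qquad45\,|\,03\,|\,12\]
of the classes. Each even class is grouped with each odd class exactly once, so the three values of $e_2(q)$ sum to $6E+2U(1-U)$. Taking the geometric mean of the three bounds, we see that the tilings with the given densities have total weight at most $C^ne^{2n^2J}$, where
\[J=S\big(6E+2U(1-U)\big)+U\log w\ \leq\ 2S\min\{U,1-U\}+U\log w.\]
The right side is largest at some $U\in\{0,\frac12,1\}$. This proves the formula for $Z_n(w)$.

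The function $J$ is continuous on the compact set of densities satisfying \eqref{eq:quadratic}. So the densities concentrate near the points where $J=\log\max\{1,\kappa\sqrt w,w\}$. If $|\log w|<2S=\log(27/16)$, then such a point has $U=1/2$ and $E=1/12$, so every density is $1/6$. If $|\log w|>2S$, then it has $U\in\{0,1\}$ and $E=0$, so only one density is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Let $\operatorname{cov}(\Omega)$ be the number of coverings of $\Omega$. It is translation invariant and satisfies $1\leq\operatorname{cov}(\Omega\cup\Omega')\leq\operatorname{cov}(\Omega)\operatorname{cov}(\Omega')$. For any such function, the Ornstein--Weiss lemma (see \cite{CCK}) says that $3\log\operatorname{cov}(\Omega_n)/|\Omega_n|$ has a limit $S'$ that is the same for all sequences as in the theorem. A tiling of a torus is determined by the covering it induces on a fundamental domain, so Theorem~\ref{thm:phase} gives $S'\geq S$.

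Fix $H\geq2$. Translates of a piece of the strip of length $L$ cover the plane, with one translate for every $L(H-1)$ faces. By submultiplicativity, this piece has at least $e^{S'L(H-1)}$ coverings. These coverings are the walks in a finite directed graph whose vertices are the coverings of a piece of length $1$. That graph has spectral radius at least $e^{S'(H-1)}$. Hence, for infinitely many $N$, the strip has at least $e^{(S'(H-1)-1)N}$ coverings of period $N$. Lemmas~\ref{lem:multiplicity} and~\ref{lem:bands} now give $S'(H-1)\leq SH+C$. Letting $H\to\infty$ yields $S'\leq S$.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:open}

We have bounded the entropy at all class densities, but we have determined it only at the symmetric and frozen points. The two-parameter formula of Verberkmoes and Nienhuis \cite{VN2} remains unproved here.

\begin{question}
What is the entropy of stone tilings as a function of the class densities? Do random stone tilings of the triangular regions of Conway and Lagarias have a limit shape?
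\end{question}

Widom \cite{Widom} and Kalugin \cite{Kalugin} computed the entropy of square--triangle tilings from closely related Bethe equations. Those equations lack the involution $\xi\mapsto\xi^*$ on which Proposition~\ref{prop:poly} depends.

\begin{question}
Is there a maximum principle that proves Kalugin's formula?
\end{question}

Finally, bones do not pair a face of $\HH$ with one of its edges, so the compression of Section~\ref{sec:compress} does not apply to them.

\begin{question}
What is the entropy of tilings by stones and bones?
\end{question}

\end{document}
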